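# Generic small perturbations of a slowly expanding Newtonian universe form shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the isothermal Euler–Poisson system on a three-torus with scale factor $\tau^\alpha$. Small perturbations of the homogeneous solution are known to be global for $\alpha>2/3$. We prove that at the Einstein–de Sitter rate $\alpha=2/3$, an open dense set of perturbation profiles forms a shock at every sufficiently small amplitude. No symmetry, compression or irrotationality is assumed. We also find the exact leading asymptotics of the shock time. For nearly irrotational data the same holds when $1/2<\alpha<2/3$ and, without gravity, when $0\le\alpha<2/3$. The last case includes the classical isothermal Euler equations on $\mathbb T^3$.

## 1. Introduction

In the expansion-normalised variables of [1], a self-gravitating fluid with pressure $K\rho$, $K>0$, satisfies

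$$
\begin{aligned}
&\tau^{\alpha}\partial_\tau L+v\cdot\nabla L+\operatorname{div}v=0,\\
&\tau^{\alpha}\partial_\tau v+v\cdot\nabla v+K\nabla L+\alpha\tau^{\alpha-1}v=G\tau^{-\alpha}\mathcal K\rho
\end{aligned}\tag{1}
$$

on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, for $\tau\ge1$. Here $\rho=e^L$ has mean $\langle\rho\rangle=1$, the constant $G\in\mathbb R$ is the strength of gravity, and $\mathcal K\rho=\nabla(-\Delta)^{-1}(\rho-\langle\rho\rangle)$.

### Previous results

Fajman, Maliborski, Ofner, Oliynyk and Wyatt [1] proved small-data global existence for $\alpha>2/3$. For $\alpha\le2/3$ they gave numerical evidence of shocks, in plane symmetry and with gravity switched off.

For the relativistic analogue without self-gravity, stability above the corresponding threshold is proved in [2]. At and below that threshold, Ofner and Oliynyk [3] constructed sequences of small plane-symmetric data that form shocks. At the critical rate their data are small only in $H^2$. Speck [4] treated radiation fluids on $\mathbb R^3$ by conformal invariance. For $G=0$, (1) is an Euler system with time-dependent damping, for which blow-up on the line was studied by Pan [5].

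Without expansion, blow-up of periodic solutions in one dimension goes back to Lax [6]. Small compactly supported data in higher dimensions were treated by Alinhac [7] under a nondegeneracy condition, and by Christodoulou [8] and Christodoulou–Miao [9] under a compression condition. Klainerman, Wang, Yang and Yu [10] recently covered all small compactly supported irrotational perturbations on $\mathbb R^3$. Shock formation is also known near simple plane waves [11, 12] and near steep self-similar profiles [13, 14].

These results do not apply to general small periodic data. On a torus, waves of comparable size travel in infinitely many directions and never separate. They cross the steepening front a number of times that is unbounded as the amplitude tends to zero.

### The result

Put $t=t_{\rm in}\tau^{1-\alpha}$ with $t_{\rm in}=\sqrt K/(1-\alpha)$, and measure $v$ in units of $\sqrt K$. Then $U=(L,v)$ solves

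$$
\partial_tU+v\cdot\nabla U+\mathcal AU+\frac{2b}{t}(0,v)=g\,(0,\mathcal K\rho),\tag{2}
$$

where

$$
b=\frac{\alpha}{2(1-\alpha)},\qquad g=\frac GK\Big(\frac t{t_{\rm in}}\Big)^{-2b}.
$$

Here $\mathcal A=A^j\partial_j$ has symbol $A(\xi)(L,v)=(\xi\cdot v,\xi L)$. We assume throughout:

$$
0\le\alpha\le 2/3,\qquad\text{and }\alpha>1/2\text{ if }G\ne0.\tag{H}
$$

Let $\mathcal X$ be the space of smooth $f=(f^0,f^v):\mathbb T^3\to\mathbb R\times\mathbb R^3$ with $\langle f^0\rangle=0$. Let $\mathbb P$ be the projection onto divergence-free fields, constants included. For $f\in\mathcal X$, solve the linear Jeans equation

$$
\Big(\partial_t^2+\frac{2b}t\partial_t-\Delta-g\Big)L_{\rm lin}=0,\qquad (L_{\rm lin},\partial_tL_{\rm lin})(t_{\rm in})=(f^0,-\operatorname{div}f^v).
$$

We show in Section 2 that, as $t\to\infty$,

$$
t^bL_{\rm lin}=\sum_\omega\Phi_\omega(\omega\cdot x-t)+o(1).
$$

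The sum runs over the directions $\omega=k/|k|$ with $k\in\mathbb Z^3\setminus0$. The periodic function $\Phi_\omega$ has frequencies in $\{l\ne0: l\omega\in\mathbb Z^3\}$. Define

$$
\frac1{s_*}=\max_{\omega,\sigma}\big(-\Phi_\omega'(\sigma)\big).
$$

Call $f$ *nondegenerate* if the maximum is attained at exactly one pair $(\omega_*,\sigma_*)$, with $\sigma_*$ taken modulo the lattice period, and $\Phi_{\omega_*}'''(\sigma_*)>0$. Finally set

$$
a(t)=\varepsilon t^{-b},\qquad s(t)=\int_{t_{\rm in}}^ta .
$$

**Theorem.** *Assume (H), and let $f_\varepsilon\to f$ in $\mathcal X$ as $\varepsilon\to0$. If $\alpha<2/3$, assume also that $\mathbb Pf_\varepsilon^v=O(\varepsilon)$ in $C^\infty$. Let $[t_{\rm in},t_\varepsilon)$ be the maximal interval of existence of the smooth solution of (2) with data $(\rho,v)=(1,0)+\varepsilon f_\varepsilon$.*

*(a) For every $f$, $\liminf s(t_\varepsilon)\ge s_*$.*

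*(b) If $f$ is nondegenerate, then $t_\varepsilon<\infty$ for all small $\varepsilon$, and $s(t_\varepsilon)\to s_*$. The singularity is a shock. On $[t_{\rm in},t_\varepsilon)$ the solution satisfies $|U|\le C\varepsilon t^{-b}$ and is bounded in $C^{1/3}(\mathbb T^3)$, while for $t$ near $t_\varepsilon$*

$$
\min_x\ \omega_*\cdot\nabla L=-\frac{1+o(1)}{t_\varepsilon-t}\qquad(\varepsilon\to0).
$$

*(c) The nondegenerate $f$ form an open dense subset of $\mathcal X$, and of its subspace $\{\mathbb Pf^v=0\}$.*

In cosmic time, (b) says that the shock time $\tau_\varepsilon$ satisfies

$$
\varepsilon\log\tau_\varepsilon\to3s_*\quad(\alpha=\tfrac23),\qquad
\varepsilon\,\tau_\varepsilon^{1-3\alpha/2}\to(1-b)\,t_{\rm in}^{\,b-1}s_*\quad(\alpha<\tfrac23).
$$

So the threshold of [1] is sharp for the full self-gravitating system, and the critical rate is unstable. The second formula gives the exponent fitted numerically in [1]. Since $f_\varepsilon$ may vary with $\varepsilon$, the theorem yields open sets of shock-forming data that are small in every $H^k$. To my knowledge, (b) is new even for $\alpha=G=0$.

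The theorem does not cover the self-gravitating case $\alpha\le1/2$, where $g$ is not integrable. For degenerate $f$, such as an exact standing wave, it gives only the lower bound (a).

### Method

Let $h$ be, roughly, the amplitude near the shock time, and let $m$ be the remaining slow time $s$.

Section 2 reduces (2) to decoupled Burgers equations while $m\gtrsim1$. This follows the averaging methods of [15, 16, 17]. Section 3 removes the first wave to break and computes its interaction with all the others.

Section 4 controls the error by a weighted energy estimate. The direct estimate reaches only $m\gg h^{4/7}$. An uncertainty inequality carries it slightly beyond $h^{4/7}$.

Section 5 reaches the shock in characteristic coordinates, by an argument that requires $m\ll h^{4/7}$. It uses Christodoulou's ideas of characteristic fluxes and singular top-order energies [8], and Alinhac's good unknown [18].

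We use the standard local theory [19]: smooth solutions exist locally and continue while $\|U\|_{C^1}$ stays bounded. The smoothing term $\mathcal K\rho$ does not affect it. From now on, $o(1)$ refers to $\varepsilon\to0$ and is uniform in the other variables.

## 2. The weakly nonlinear stage

The slow time $s$ will always be bounded, so $a\lesssim1/t$. By (H), $g$ is integrable and $|g|\lesssim1/t$. Set

$$
\hat U=(\hat L,\hat v)=a^{-1}\Big(L-\langle L\rangle,\ v+\frac bt\mathcal KL\Big).
$$

This is a variant of the energy correction in [1]. Since $\langle\rho\rangle=1$, the mean $\langle L\rangle$ is quadratically small. Using $\operatorname{div}\mathcal K\hat L=-\hat L$ and $\mathcal K\operatorname{div}=\mathbb P-1$, we obtain

$$
\partial_t\hat U+v\cdot\nabla\hat U+\mathcal A\hat U+\frac bt(0,\mathbb P\hat v)=\gamma\,(0,\mathcal K\hat L)+(c(t),\mathcal R).\tag{3}
$$

Here $\gamma=g+(b^2-b)t^{-2}$ is integrable, $c(t)$ is constant in space, and

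$$
a\mathcal R=\tfrac bt[v\cdot\nabla,\mathcal K]L+g\,\mathcal K(e^L-1-L).
$$

Decompose

$$
\hat U=(0,\mathbb P\hat v)+\sum_\omega F_\omega(t,\omega\cdot x-t)\,(1,\omega),\qquad F_\omega(t,\sigma)=\sum_{l\omega\in\mathbb Z^3\setminus 0}F_{\omega,l}(t)e^{il\sigma},
$$

and put $\|F\|_k^2=\sum|l|^{2k}|F_{\omega,l}|^2$.

**Proof of (c).** The linearisation of (3) gives

$$
\dot F_{\omega,l}=-\frac{\gamma}{2il}\big(F_{\omega,l}+e^{2ilt}F_{-\omega,-l}\big).
$$

These are $2\times2$ systems whose coefficients are integrable, uniformly in $(\omega,l)$. Hence $F(t)\to\Phi$ in every norm. Moreover, $f\mapsto\Phi$ vanishes on divergence-free velocities and is an isomorphism from $\{\mathbb Pf^v=0\}$ onto the families with all norms finite.

Nondegeneracy is an open condition because $\|\Phi'_\omega\|_\infty\to0$ as $\omega$ runs through the directions. For density, choose a maximising pair $(\omega,\sigma_*)$. Subtract from $\Phi_\omega$ a small positive multiple of $\sin l_0(\sigma-\sigma_*)$, where $l_0$ is the least positive frequency. ∎

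Let $\varepsilon'=\varepsilon$ if $b=1$, and $\varepsilon'=\varepsilon^2$ if $b<1$. Our data satisfy

$$
\|\mathbb Pv\|_{H^k}\lesssim_k\varepsilon't^{-2b}\quad\text{for all }k.\tag{V}
$$

In both cases (V) implies $\mathbb P\hat v=O(1/t)$.

**Lemma 1.** *While $s$ and $\|\hat U\|_{H^3}$ stay bounded, condition (V) and bounds on all $\|\hat U\|_{H^k}$ propagate. There is then $F^\sharp=F+O(1/t)$ such that*

$$
\partial_tF^\sharp_\omega+aF^\sharp_\omega\partial_\sigma F^\sharp_\omega+\tfrac g2\partial_\sigma^{-1}F^\sharp_\omega=O(t^{-2}).\tag{4}
$$

*Both error bounds hold in every norm $\|\cdot\|_k$.*

*Proof.* The usual energy estimate for (3) gives

$$
\tfrac d{dt}\|\hat U\|_{H^k}\lesssim(a+|\gamma|)\|\hat U\|_{H^k}.
$$

The field $t^{2b}\operatorname{curl}v$ solves the usual homogeneous vorticity equation, and $\int\|v\|_{H^k}dt\lesssim1$. The quantity $t^{2b}\langle\rho v\rangle$ is conserved, and $\langle v\rangle=\langle\rho v\rangle+O(a^2)$. Thus (V) propagates.

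The remainder $\mathcal R$, and all terms containing $\mathbb P\hat v$, now contribute $O(t^{-2})$ to $\dot F$. So

$$
\begin{aligned}
\dot F_{\omega,l}={}&-a\!\!\sum_{l_1\omega_1+l_2\omega_2=l\omega}\!\! il_2\,(\omega_1\cdot\omega_2)\frac{1+\omega\cdot\omega_2}{2}\,F_{\omega_1,l_1}F_{\omega_2,l_2}\,e^{i(l-l_1-l_2)t}\\
&-\frac g{2il}\big(F_{\omega,l}+e^{2ilt}F_{-\omega,-l}\big)+O(t^{-2}).
\end{aligned}
$$

If $\omega_1\neq\omega_2$, then

$$
|(l_1+l_2)^2-l^2|=2|l_1l_2|(1-\omega_1\cdot\omega_2)\ge|l_1l_2|^{-1},
$$

because non-parallel integer vectors have cross product of length at least one. If $\omega_1=\omega_2=-\omega$, then $|l-l_1-l_2|=2|l|$. Hence, unless $\omega_1=\omega_2=\omega$,

$$
|l-l_1-l_2|\gtrsim(|l_1|+|l_2|)^{-3}.
$$

Integrate every oscillating term by parts in time, using $\dot F=O(1/t)$. This loses finitely many derivatives. The boundary terms define $F^\sharp-F$, and the non-oscillating terms give (4). ∎

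**Proposition 2.** *Let $\Psi=(\Psi_\omega)$ solve $\partial_s\Psi_\omega+\Psi_\omega\partial_\sigma\Psi_\omega=0$ on $[0,s']$, with all norms bounded. Suppose that at times $t'=t'(\varepsilon)\to\infty$ with $s(t')\le s'$, (V) holds and $F-\Psi=o(1)$ in every norm.*

*Then the solution exists until $s=s'$, and both properties persist. If $F_\omega(t')=O(1/t')$ in every norm for some $\omega$, this bound persists too.*

*Proof.* Under a bootstrap bound on $\|\hat U\|_{H^3}$, (4) gives

$$
\tfrac d{dt}\|F^\sharp-\Psi\|_k\lesssim a\|F^\sharp-\Psi\|_k+|g|+t^{-2}\qquad(k\ge3).
$$

The constants are uniform in $\omega$, since all periods are at most $2\pi$. Gronwall's inequality closes the bootstrap. The last claim follows from $\frac d{dt}\|F^\sharp_\omega\|_k\lesssim a\|F^\sharp_\omega\|_k+t^{-2}$. ∎

**Proof of (a).** On bounded time intervals, $\hat U$ converges to the linear solution. So $F(t')\to\Phi$ and $s(t')\to0$ if $t'\to\infty$ slowly enough.

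Let $\Psi(0)=\Phi$. For $s<s_*$ we have

$$
\|\partial_\sigma\Psi_\omega\|_\infty\le\frac{\|\Phi_\omega'\|_\infty}{1-s/s_*},\qquad \tfrac d{ds}\|\Psi_\omega\|_k\lesssim\|\partial_\sigma\Psi_\omega\|_\infty\|\Psi_\omega\|_k .
$$

Thus Proposition 2 applies for every $s'<s_*$. ∎

The rest of the paper proves (b).

## 3. The breaking wave and its background

Rotate coordinates so that $\omega_*=e_1$, and write $\Phi=\Phi_{e_1}$ and $x=(x_1,y)$. The planes $x_1=\text{const}$ are flat two-tori, which fibre $\mathbb T^3$ over the period circle of $\Phi$. A repeated index $i$ runs over $2,3$.

We choose constants in this order:

1. An absolute even integer $n$, fixed in Section 5.
2. A number $c_0\in(0,1/50]$ depending only on $n$ and $\Phi$, fixed in Section 4. Put $\eta=c_0/30$.
3. A small $\delta>0$.

Define $t_0$ by $s(t_0)=s_*-\delta$, and let $h=1/t_0$. For small $\delta$, and then small $\varepsilon$, we have on $|s-s_*|\le\delta$

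$$
t\le h^{-1-\eta/2},\qquad h^{1+\eta}\le a\lesssim h.\tag{5}
$$

We write $\mathcal O(\varsigma)$ for a smooth function of $(t,x,\sigma)$ whose derivatives of every order, including order zero, are $O(\varsigma)$.

### The background

Let $\tilde U$ be the exact solution of (2) with

$$
\tilde U(t_0)=U(t_0)-aF_{e_1}(t_0,x_1-t_0)(1,e_1)+(c,0).
$$

The constant $c=O(h^2)$ is chosen so that $\langle\tilde\rho\rangle=1$.

Apply Proposition 2 with $\Psi_{e_1}$ replaced by zero. The other Burgers waves stay smooth beyond $s_*+\delta$. So $\tilde U$ exists until $s_*+\delta$, and $\tilde F_{e_1}=O(h)$. By (3), $\partial_t^j\tilde F=O(1/t)$ for $j\geq1$. Therefore

$$
\tilde U=a\sum_{\omega\ne e_1}\tilde F_\omega(t,\omega\cdot x-t)(1,\omega)+\mathcal O(h^2)=\mathcal O(a).
$$

Define

$$
\psi=-a\sum_{\omega\ne e_1}\frac{\omega\cdot e_1}{1-\omega\cdot e_1}\,(\partial_\sigma^{-1}\tilde F_\omega)(t,\omega\cdot x-t),\qquad \theta=x_1-t-\psi,\qquad\nu=|\nabla\theta| .
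$$

At frequency $l$ the denominator is $\gtrsim l^{-2}$. Hence $\psi=\mathcal O(a)$, and

$$
(\partial_t+\partial_1)\psi-\tilde v_1,\quad \psi_{tt}-\Delta\psi,\quad \partial_t\tilde v+\nabla\tilde L,\quad\operatorname{curl}\tilde v\quad\text{are all }\mathcal O(h^2).\tag{6}
$$

### The profile

We solve

$$
R_t+RR_\theta+\tfrac btR=-\tfrac g2\partial_\theta^{-1}R,\qquad R(t_0)=aF_{e_1}(t_0),
$$

in Lagrangian form, with $\theta=\Theta(t,\sigma)$ and $R=a\varphi(t,\sigma)$. Put $J=\Theta_\sigma$. Let $\mathcal I\varphi$ be the primitive of $(\varphi-\langle\varphi J\rangle)J$ normalised by $\langle J\mathcal I\varphi\rangle=0$. The equations become

$$
\Theta_t=a\varphi,\qquad\varphi_t=-\tfrac g2\mathcal I\varphi .
$$

We take $\Theta(t_0)=\sigma+(s_*-\delta)\Phi(\sigma)$, so that $\varphi(t_0)=\Phi+o(1)$.

This is a polynomial ODE in each $C^k$, and it preserves $\langle\varphi J\rangle=0$. Since $\int_{t_0}^\infty|g|=o(1)$, the solution exists for $|s-s_*|\le\delta$, even after $J$ vanishes. In every $C^k$,

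$$
\Theta=\sigma+s\Phi+o(1),\qquad\varphi=\Phi+o(1).\tag{7}
$$

Put $R_j=a\mathcal I^j\varphi$ for $j=0,1,2$, so that $R_0=R$. As functions of $(t,\sigma)$,

$$
R_j=\mathcal O(a),\quad\partial_tR_j=\mathcal O(h^2),\quad\partial_\sigma R_{j}=JR_{j-1},\quad \partial_tR=-\tfrac btR-\tfrac g2R_1 .
$$

By nondegeneracy, $J$ first vanishes at a single point $(\bar s,\bar\sigma)=(s_*,\sigma_*)+o(1)$. Let $m=\bar s-s$. Near $\sigma_*$, (7) gives

$$
J(s,\sigma)=J(\bar s,\sigma)+(1+o(1))\,m\,|J_s(s,\sigma)|,\qquad J(\bar s,\sigma)\simeq|\sigma-\bar\sigma|^2.
$$

Elsewhere $J\simeq1$. Since $R_\theta=aJ_s/J$, we get for $m>0$ and small $\delta$

$$
J\simeq m+|\sigma-\bar\sigma|^2,\qquad|J_\sigma|\lesssim J^{1/2},\qquad -Ca\le-R_\theta\le\frac{(1+o(1))\,a}{m+c|\sigma-\bar\sigma|^2}.\tag{8}
$$

The constants in (8) depend only on $\Phi$.

### The error equation

We make $\sigma$ a function of $(t,x)$ through

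$$
\theta=\Theta(t,\sigma)+\zeta(t,\sigma,y).
$$

In Section 4 we take $\zeta=0$. In Section 5, $\zeta$ will solve an eikonal equation. Let $\partial_\theta$ denote the derivative at fixed $(t,y)$, and set

$$
p=(0,\nabla_y\zeta),\qquad N=\nabla\theta-p,\qquad\mathfrak e=\theta_t+v\cdot N+|N|-R-\zeta_t .
$$

With $e_\pm=(1,\pm e_1)$, define

$$
r_0=(1+\psi_t)(\nu,\nabla\theta),\qquad r_1=(-\psi_{tt},\nabla\psi_t)-\tfrac b{2t}e_-,\qquad r_2=-\tfrac g4e_- .
$$

Let $\mathbf n,\mathbf t_1,\mathbf t_2$ be the Gram–Schmidt frame of $\nabla\theta,e_2,e_3$. Let $Q$ be the orthogonal matrix with columns $(1,\mathbf n)/\sqrt2$, $(0,\mathbf t_1)$, $(0,\mathbf t_2)$, $(1,-\mathbf n)/\sqrt2$. It equals a constant matrix plus $\mathcal O(a)$.

Define the errors $W=(W^0,\dots,W^3)$ and $E$ by

$$
V:=U-\tilde U=\sum_{j=0}^2R_jr_j+QW,\qquad E=E^\circ+R_1e_1,\qquad E^\circ=\mathcal K(\rho-\tilde\rho).
$$

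In the coordinates $(t,\sigma,y)$, the operator $\mathcal L=\partial_t+(v^j+Q^TA^jQ)\partial_{x_j}$ takes the form

$$
\mathcal L=\partial_t+B^i\partial_i+(M+\mathfrak e)\partial_\theta ,
$$

where

$$
B^i=v^i+Q^TA^iQ,\qquad M=Q^T(A(N)-|N|)Q=-\nu D+\mathcal O(1)p,\qquad D=\operatorname{diag}(0,1,1,2).
$$

Here and below, an $\mathcal O$-coefficient that multiplies an unknown may also depend smoothly on $(W,p)$.

**Lemma 3.** *We have*

$$
\mathcal LW+(M+\mathfrak e)\,Q^T\big[(\partial_\theta R)\,r_0-(\partial_\theta\zeta)(Rr_1+R_1r_2)\big]=S,\tag{9}
$$

$$
S=gQ^T(0,E)-\tfrac{2b}tI_0W+\mathcal O(a)W+\mathcal O(h^2)(p,\mathfrak e)+\mathcal O(h^3),
$$

*where $I_0\ge0$ is a constant matrix. Moreover, with $\mathcal C=(\operatorname{div},\operatorname{curl})$,*

$$
\mathfrak e+\zeta_t=\nu\frac{W^0-W^3}{\sqrt2}+\mathcal O(h^2)+\big(\mathcal O(h)+\mathcal O(1)(W,p)\big)p,\tag{10}
$$

$$
\mathcal CE=\mathcal O(h^2)+\mathcal O(1)W+\mathcal O(h)(p,\partial_\theta\zeta),\qquad\int E\,dx=e_1\!\int R_1\,dx.\tag{11}
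$$

*Proof.* For $Y=(Y^0,Y^v)$ let

$$
PY=(\partial_t+v\cdot\nabla+\mathcal A)Y+Y^v\cdot\nabla\tilde U+\tfrac{2b}t(0,Y^v).
$$

Then $PV=g(0,E)-gR_1(0,e_1)$, and

$$
P(R_jr_j)=(\partial_tR_j)r_j+R_jPr_j+(\partial_\theta R_j)\big(A(N)-|N|+\mathfrak e\big)r_j.\tag{12}
$$

For $j\ge1$ we have $\partial_\theta R_j=(1-\partial_\theta\zeta)R_{j-1}$. Up to terms displayed in (9), the coefficients of $R$ and of $R_1$ are therefore

$$
(A^1-1)r_1+(\partial_t+\mathcal A)r_0+\partial_1\tilde U-\tfrac bte_-,\qquad (A^1-1)r_2+(\partial_t+\mathcal A)r_1-\tfrac g2e_- .
$$

Now $(A^1-1)e_-=-2e_-$, and

$$
r_0=e_++(\psi_t-\partial_1\psi,\ \psi_te_1-\nabla\psi)+\mathcal O(h^2).
$$

Write $\Box=\partial_t^2-\Delta$. Modulo $\mathcal O(h^2)$, the two coefficients equal

$$
\big(\partial_t(\partial_t+\partial_1)\psi+\Box\psi+\partial_1\tilde L,\ \ \partial_1\tilde v-\nabla(\partial_t+\partial_1)\psi\big),\qquad(-\Box\psi_t,0).
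$$

Both are $\mathcal O(h^2)$ by (6). The matrix $I_0=Q^T\operatorname{diag}(0,1,1,1)Q$ is constant because the first row of $Q$ is constant. This proves (9).

Identity (10) follows from $\theta_t+\tilde v\cdot\nabla\theta+\nu=\mathcal O(h^2)$. For (11), use $\mathcal CE^\circ=(\tilde\rho-\rho,0)$, together with

$$
\rho-\tilde\rho=R+\mathcal O(h^2)+\mathcal O(1)W,\qquad\nabla R_1=(1-\partial_\theta\zeta)RN.\qquad∎
$$

## 4. The intermediate stage

Let $m_1=h^{4/7+\eta}$, and define $t_1$ by $m(t_1)=m_1$. In this section $\zeta=0$ and $t_0\le t\le t_1$. We use the coordinates $(t,\theta,y)$ and the norm of $L^2(d\theta\,dy)$.

Put $\ell=m^{3/2}$ and $q=a/m=-\dot m/m$. By (5),

$$
h/\ell\le h^\eta,\qquad h^2/\ell\le h^\eta q.
$$

For a small constant $\kappa>0$, let $X=\kappa\ell\partial_\theta$. We commute with $\Gamma=X^jZ^k$, where $Z^k$ is any monomial of degree $k$ in $\partial_t,\partial_2,\partial_3$, and $|\Gamma|=j+k$.

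**Proposition 4.** *The solution exists on $[t_0,t_1]$ and satisfies $|W|\lesssim a$. At $t=t_1$,*

$$
\sum_{|\Gamma|\le n}\|\Gamma W\|\lesssim h^{12/7+15\eta}.
$$

*Proof.* Let

$$
\mathcal E=\sum_{|\Gamma|\le n+1}w_\Gamma\|\Gamma W\|^2,
$$

where $w_\Gamma=m^{1/2}$ for $\Gamma=Z^{n+1}$ and $w_\Gamma=1$ otherwise. At $t_0$ all spatial derivatives of $W$ are $O(h^2)$. By the equation, so are its time derivatives. We make the bootstrap assumption

$$
|\Gamma W|\le h^\eta\ell q\qquad(|\Gamma|\le n-2).\tag{13}
$$

Since $Q^Tr_0=\sqrt2\,\nu(1+\psi_t)\,\mathbf e_0$, with $\mathbf e_0=(1,0,0,0)$, equation (9) becomes

$$
\partial_tW+B^i\partial_iW+(R+\mathfrak e-\nu D)\partial_\theta W+R_\theta(W^0-W^3)\mathbf e_0=S+R_\theta\big(\mathcal O(h^2)+\mathcal O(h)W\big)\mathbf e_0.\tag{14}
$$

*Step 1: preliminary bounds.* We have $\partial_\theta=J^{-1}\partial_\sigma$ and $\partial_t|_\theta=\partial_t|_\sigma-R\partial_\theta$. By (8), each $\partial_\theta$ applied to $R_\theta$ or $\sigma$ costs at most $J^{-3/2}$, and each $\partial_t$ costs at most $hJ^{-3/2}$. Hence $\Gamma\mathcal O(\varsigma)=O(\varsigma)$, and

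$$
|X^jZ^kR_\theta|\lesssim\kappa^j(h/\ell)^k\,\frac aJ,\qquad|\Gamma\partial_tR|\lesssim hq,\qquad\|a/J\|\lesssim am^{-1/4}.\tag{15}
$$

For $k=0$, the constant in the first bound depends only on $\Phi$ and $j$.

Commute (11) with $\Gamma$ and use the div–curl estimate. The commutator is bounded by $(h/\ell)\sum\|\Gamma'E\|$ and can be absorbed. The means are controlled by the second identity in (11), since $\int R_1d\theta=0$ and $dx=(1+\mathcal O(h))\,d\theta\,dy$. Thus

$$
\sum_{|\Gamma|\le n+1}\|\Gamma E\|\lesssim h^2+m^{-1/4}\mathcal E^{1/2}.
$$

The last three rows of (14) can be solved for $\partial_\theta W'$, where $W'=(W^1,W^2,W^3)$. For $|\Gamma|\le n$ this gives

$$
\|\partial_\theta\Gamma W'\|+\|\Gamma W'\|_{L^\infty_\theta L^2_y}\lesssim m^{-1/4}\mathcal E^{1/2}+h^3.\tag{16}
$$

*Step 2: negligible terms.* Apply $\Gamma$ to (14) and pair with $2w_\Gamma\Gamma W$. Call a term negligible if it is at most

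$$
C\big(am^{-1/2}+t^{-2}+h^\eta q\big)\mathcal E+Ch^3m^{-1/4}\mathcal E^{1/2}.
$$

The following terms are negligible.

- The right side of (14), by Step 1. The principal damping term has a favourable sign, and its commutators carry a factor $t^{-2}$.
- Terms with a derivative on $B^i$ or $\nu$, by (13) and (16). They carry a factor $O(a)$.
- Terms with a derivative on $\mathfrak e$. By (10) and (13), they carry a factor $\ell^{-1}(h^2+h^\eta\ell q)\lesssim h^\eta q$. They contain $Z^{n+1}W$ only if $\Gamma=Z^{n+1}$, so no power of $m$ is lost.
- Terms with a time derivative on $R$ or $R_\theta$, by (15).

*Step 3: main terms.* Fix $Z^k$ and let $Y_j=X^jZ^kW$. Up to negligible terms,

$$
\begin{aligned}
\frac d{dt}\|Y_j\|^2\le{}&-3jq\|Y_j\|^2+\int(-R_\theta)\Big(2j|Y_j|^2+(Y_j^0)^2-2Y_j^0Y_j^3-|Y_j'|^2\Big)\\
&+C_1\kappa q\,\|Y_j\|\sum_{j'<j}\|Y_{j'}\|,
\end{aligned}
$$

with $C_1=C_1(n,\Phi)$. The first term comes from differentiating $\ell^{2j}$. The quadratic form $(Y^0)^2-2Y^0Y^3-|Y'|^2$ has norm $\sqrt2$. We use (8) in three cases.

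If $j\ge1$, the first line is at most $(\sqrt2-1+o(1))\,q\|Y_j\|^2$.

If $j=0$ and $k=n+1$, the weight $m^{1/2}$ reduces the growth rate to $(\sqrt2-\frac12+o(1))\,q$.

If $j=0$ and $k\le n$, the terms containing $Y_0'$ are negligible by (15) and (16). What remains is at most

$$
(1+o(1))\,q\int\frac{m}{m+c|\sigma-\bar\sigma|^2}|Y_0|^2 .
$$

Outside $I=\{|\sigma-\bar\sigma|^2\le\kappa m\}$, the fraction is at most $1-c\kappa/2$. The $\theta$-length of $I$ is $\lesssim\sqrt\kappa\,\ell$. Comparing $I$ with an adjacent interval of the same length gives the uncertainty inequality

$$
\kappa\|Y_0\|^2\le3\kappa\|Y_0\|_{L^2(I^c)}^2+C\|Y_1\|^2 .
$$

So the integral is at most $(1-c'\kappa)\|Y_0\|^2+\frac18\|Y_1\|^2$, with $c'=c'(\Phi)>0$.

Finally, the $C_1$-term is at most $\frac18q\|Y_j\|^2+C\kappa^2q\sum_{j'<j}\|Y_{j'}\|^2$. Summing over $\Gamma$, the total growth rate for small $\kappa$ is at most $(1-c'\kappa+C\kappa^2+o(1))\,q$. Fix $\kappa=\kappa(n,\Phi)$ small. For some $c_0=c_0(n,\Phi)\in(0,1/50]$ we obtain

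$$
\frac d{dt}\mathcal E^{1/2}\le\Big((\tfrac12-c_0)q+Cam^{-1/2}+Ct^{-2}\Big)\mathcal E^{1/2}+Ch^3m^{-1/4}.
$$

*Step 4: closing the bootstrap.* Since $a\,dt=-dm$, Gronwall's inequality and (5) give

$$
\mathcal E^{1/2}\lesssim h^{2-\eta}m^{-1/2+c_0}.
$$

Sobolev embedding costs a factor $\ell^{-1/2}$. Since $4c_0/7\ge17\eta$, we get for $|\Gamma|\le n-2$

$$
\frac{|\Gamma W|}{\ell q}\lesssim h^{1-2\eta}m_1^{-7/4+c_0}\le h^{13\eta}.
$$

This improves (13). Setting $m=m_1$ in the bound for $\mathcal E$ finishes the proof. ∎

## 5. The final stage

### 5.1 Set-up

Put

$$
\lambda=m_1^{3/2},\qquad T=m_1/a(t_1),\qquad\beta=h^{12/7+10\eta}.
$$

These are the width of the front, the remaining time, and the allowed error. We have $h^{-3/7+\eta}\lesssim T\le h^{-3/7}$, and

$$
T^2\lambda\le h^{3\eta/2},\qquad T^2\beta/\lambda\le h^{8\eta},\qquad T\beta\lambda^{-3/2}\le h^{7\eta},\qquad T\beta/\lambda\ge h^{1/2}.\tag{17}
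$$

We work within $[t_1,t_1+2T]$, where $a=(1+o(1))a(t_1)$.

Replace the label $\sigma$ by $u=\Theta(t_1,\sigma)$, and write $z=(u,y)$. Define $\zeta$ by $\mathfrak e=0$ and $\zeta(t_1)=0$. Equivalently, $\vartheta=\Theta+\zeta$ solves the Hamilton–Jacobi equation

$$
\vartheta_t=\theta_t+v\cdot N+|N|,\qquad\vartheta(t_1)=u.
$$

By the method of characteristics, $\vartheta$ stays smooth while $U$ is smooth, $p$ is small and $\vartheta$ is bounded in $C^2$.

Set $\mu=\vartheta_u$ and $\mu_*(t)=\min_z\mu\le1$. Then $\partial_\theta=\mu^{-1}\partial_u$, and $dx=\iota\mu\,dz$ with $\iota=1/\partial_1\theta=1+\mathcal O(h)$.

From now on, derivatives are taken in the coordinates $(t,u,y)$, and $\|\cdot\|$ is the norm of $L^2(dz)$. The symbol $\Gamma$ denotes a monomial in $\partial_t,\partial_2,\partial_3$ and $X=\lambda\partial_u$. Define

$$
\mathcal N_k=h^2+\sum_{|\Gamma|\le k}\|\Gamma W\|+T^{-1}\!\!\sum_{|\Gamma|\le\min(k+1,n)}\!\!\|\Gamma\zeta\| .
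$$

**Lemma 5.** $\mathcal N_n(t_1)\lesssim h^{5\eta}\beta$.

*Proof.* Let $W^{\rm old}(t,\theta,y)$ be the unknown of Section 4. Near $t_1$,

$$
W=W^{\rm old}(t,\Theta+\zeta,y)+\zeta\,Q^T\sum_jr_j\int_0^1(\partial_\theta R_j)(t,\Theta+\varsigma\zeta)\,d\varsigma ,
$$

where the $R_j$ are regarded as functions of $(t,\theta)$, as in Section 4.

Use the rescaled variables $u/\lambda$ and $\theta/\lambda$. At $t_1$ the map $\Theta/\lambda$ has bounded derivatives, because $h\le\lambda$. By (15), all derivatives of $\partial_\theta R_j$ are $O(1/T)$.

Insert the formula for $W$ into (10). This expresses each $\Gamma\partial_t\zeta$ through $W^{\rm old}$ and through derivatives of $\zeta$ with no greater total order and fewer time derivatives. Starting from $\zeta(t_1)=0$, induction on the number of time derivatives and Proposition 4 give

$$
\|\Gamma\zeta\|+\|\Gamma W\|\lesssim h^{5\eta}\beta\qquad(|\Gamma|\le n,\ t=t_1).
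$$

In products, the lower-order factors $\Gamma\zeta/\lambda$ and $\Gamma W^{\rm old}/\lambda$ are $O(\beta\lambda^{-3/2})=o(1)$ by Sobolev embedding. ∎

Let $k_0=n/2+10$. Until Section 5.6 we work on an interval on which $U$ and $\zeta$ are smooth and

$$
\mu>0,\qquad\mathcal N_{k_0-1}\le\beta.\tag{18}
$$

Put $d(u)=m_1/J(t_1,\sigma)$. By (8) and the identity $\partial_t\Theta_u=R_u$,

$$
T|\Gamma R_u|+|\Gamma(\Theta_u-1)|\lesssim d\lesssim1,\qquad\int d^2\,du\lesssim\lambda .
$$

Define a majorant $\phi(t,u)>0$ by

$$
\phi^2=d^2+(T\beta/\lambda)^2+\lambda^{-2}\sum_{|\Gamma|\le k_0-2}\int\big(T^2|\Gamma W|^2+|\Gamma\zeta|^2\big)dy .
$$

By (17), (18) and Sobolev embedding,

$$
\int\big(\phi^2+|\partial_t\phi^2|\big)du\lesssim h^{3\eta/2}T^{-2},\tag{19}
$$

$$
T|\Gamma W|+|\Gamma\zeta|\lesssim\lambda\min(\phi,h^{7\eta})\qquad(|\Gamma|\le n/2+6).\tag{20}
$$

When an equation is differentiated $n$ times, we call the terms containing $n+1$ derivatives of $\zeta$ *critical*. We will use the following rule repeatedly.

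**(C)** For $|\Gamma|\le n/2+5$, the quantities $\Gamma(\mu-1)$, $\Gamma(\nu-1)$, $\Gamma(\iota-1)$ and $\lambda^{-1}\Gamma p$ are $O(\phi)$. For $|\Gamma|\le k\le n$, apart from critical terms, each of them is $O(\phi)$ plus a function of norm $\lesssim T\mathcal N_k/\lambda$.

In every product below, at most one factor carries more than $n/2+2$ derivatives.

### 5.2 Geometry

**Lemma 6.** *We have $|R_u|\le(1+o(1))/T$, and $\dot\mu_*=-(1+o(1))/T$ almost everywhere. Moreover,*

$$
\|Y\|\lesssim\|\sqrt\mu\,Y\|+\|\sqrt\mu\,XY\|,\tag{21}
$$

$$
|x(z)-x(z')|\gtrsim|y-y'|+|u-u'|^3.\tag{22}
$$

*Proof.* Write $\sigma=\bar\sigma+\sqrt{m_1}\,\xi$. By (7), $J(t_1)/m_1$ converges in $C^\infty_{\rm loc}(\xi)$ to $(1+c_*\xi^2)/s_*$, for some $c_*>0$. Therefore

$$
TR_u=-(1+c_*\xi^2)^{-1}+o(1).
$$

This holds in $C^\infty_{\rm loc}(\xi)$. By (8), it also holds uniformly.

By (10) and (20), $X^j\zeta_{tu}=o(1/T)$ for $j\le2$. So $T\mu_t$ has the same expansion as $TR_u$, and

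$$
\mu=1-\frac{t-t_1}{T}\Big(\frac1{1+c_*\xi^2}+o(1)\Big),
$$

uniformly and in $C^2_{\rm loc}(\xi)$. For $t>t_1$, every minimum point therefore has $\xi=o(1)$. This gives the formula for $\dot\mu_*$.

If $t-t_1\le T/2$, then $\mu\ge1/3$. Otherwise $X^2\mu\gtrsim1$ on a fixed interval around $\xi=0$, and $\mu\gtrsim1$ outside it. Since $\mu>0$, there is in both cases a point $u_*(t,y)$ with

$$
\mu\gtrsim\min\big(1,|u-u_*|^2/\lambda^2\big).
$$

Hardy's inequality $\int|Y|^2du\le4\int(u-u_*)^2|Y_u|^2du$, localised at scale $\lambda$, gives (21). Integrating the lower bound in $u$ and using $|p|\le1$ gives (22). ∎

### 5.3 Gravity

The Poisson equation degenerates in these coordinates as $\mu_*\to0$. The next estimate is nevertheless uniform in $\mu_*$. Let $\Lambda=hT/\lambda$, so that $1\le\Lambda\le h^{-1/3}$.

**Lemma 7.** *For $k\le n$,*

$$
\mathcal G_k:=\sum_{|\Gamma|\le k}\|\Gamma E\|\lesssim\Lambda\mathcal N_k .
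$$

*Also $|\Gamma E|\lesssim h$ for $|\Gamma|\le n/2+3$, and $|\nabla_xE^\circ|\lesssim h$.*

*Proof.* Up to a constant, a vector field $Y$ is recovered from $\mathcal CY$ by a kernel of size $O(|x-x'|^{-2})$. By (22), this kernel is $O((|y-y'|+|u-u'|^3)^{-2})$. Its integral in $y$ is $O(1+|\log|u-u'||)$, which is square integrable. Young's inequality gives

$$
\|Y\|\lesssim\|\mu\,\mathcal CY\|_{L^1_uL^2_y}+\Big|\int Y\,dz\Big| .\tag{23}
$$

Let $C(\xi)=C^j\xi_j$ be the symbol of $\mathcal C$. Since $\int R_1\Theta_u\,du=0$, (11) reads

$$
\mu\,\mathcal CE=\mu C^i\partial_iE+C(N)\partial_uE=\mu\big(\mathcal O(h^2)+\mathcal O(1)W+\mathcal O(h)p\big)+\mathcal O(h)\zeta_u,
$$

$$
\int E\,dz=\int\big[(1-\iota\mu)E+\big((\iota-1)\Theta_u+\iota\zeta_u\big)R_1e_1\big]dz .
$$

Apply $\Gamma$, with $|\Gamma|\le k$, and use (23). The second identity is needed only when $\Gamma$ is a power of $\partial_t$, since otherwise $\int\Gamma E\,dz=0$. Apart from critical terms, there are three kinds of contribution.

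- Terms without $E$ are $O(\Lambda\mathcal N_k)$.
- Terms containing $E$ with a pointwise bounded coefficient are at most $C(\|\phi\|_{L^2_u}+h/\lambda)\,\mathcal G_k=o(1)\,\mathcal G_k$, by (C). They are absorbed.
- The remaining terms occur only for $k>n/2+5$. They are at most $C(T/\lambda)\mathcal N_k\,\mathcal G_{n/2+5}$.

Taking first $k\le n/2+5$, we get the estimate in that range, and in particular $\mathcal G_{n/2+5}\lesssim\Lambda\beta$. Since $T\beta/\lambda\le1$, the estimate follows for all $k<n$.

Sobolev embedding gives $|\Gamma E|\lesssim\Lambda\beta\lambda^{-1/2}\le h$ in the stated range. Next, $\partial_iE^\circ=\partial_iE$ and $|\mathcal CE^\circ|\lesssim h$. As $C(N)$ is injective, $|\nabla_xE^\circ|\lesssim h$.

For $|\Gamma|=n$, put $\chi=\Gamma\zeta$. The critical terms in $\Gamma\big[\mu\mathcal CE^\circ-\mu(\tilde\rho-\rho,0)\big]$ are

$$
-\big(\chi_uC(N)+\mu\,\partial_i\chi\,C^i\big)\partial_\theta E^\circ=-\mu\,\mathcal C(\chi\,\partial_\theta E^\circ)+\mu\chi\,\mathcal C\partial_\theta E^\circ .
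$$

Here $|\mu\,\mathcal C\partial_\theta E^\circ|\lesssim|\partial_u(\rho-\tilde\rho)|+h^2\lesssim1/T$. So we apply (23) to $\Gamma E-\chi\,\partial_\theta E^\circ$ instead. The critical term in the mean is $-\int\iota\chi_uE^\circ dz$, which we integrate by parts. The additional errors are $O((h+T^{-1})\|\chi\|)=O(\mathcal N_n)$. ∎

### 5.4 The commuted equations

Let $\mathcal P=\partial_tW+B^i\partial_iW-S$. Equation (9) becomes

$$
\mu\mathcal P+M\partial_uW=H:=MQ^T\big[\zeta_u(Rr_1+R_1r_2)-R_ur_0\big].\tag{24}
$$

Since $DQ^Tr_0=0$, we have $H=\mathcal O(1)R_u\,p+\mathcal O(h^2)\zeta_u$.

The eigenvalues of $M$ are $0,-|N|,-|N|,-2|N|$. Let $\Pi$ be the orthogonal projection onto its range, and let $\Pi^\perp=1-\Pi$. Then $\Pi$ equals a constant matrix plus $\mathcal O(1)p$, and (24) implies $\Pi^\perp\mathcal P=0$.

Divide (24) by $\nu$ and apply $\nu\mu^{-1}\Pi\Gamma$. Add the identity $\Gamma(\Pi^\perp\mathcal P)=0$. The result is

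$$
\mathcal L\,\Gamma W=S_\Gamma+\mu^{-1}\Pi H_\Gamma,\tag{25}
$$

where

$$
S_\Gamma=\Gamma S-[\Gamma,B^i]\partial_iW-[\Gamma,\Pi^\perp]\mathcal P,
$$

$$
\nu^{-1}H_\Gamma=\Gamma(H/\nu)-[\Gamma,\mu/\nu]\mathcal P-[\Gamma,M/\nu]\partial_uW .
$$

Thus the singular factor $\mu^{-1}$ occurs only in the range of $\Pi$.

For $|\Gamma|=k\le n$, and apart from critical terms,

$$
\|S_\Gamma\|\lesssim h^{2/3}\mathcal N_k,\qquad\|\phi^{-1}H_\Gamma\|\lesssim\mathcal N_k.\tag{26}
$$

To see this, note that derivatives of $\mathcal P$ of order less than $k$ have norm $O(\mathcal N_k)$. By (20) and Lemma 7, those of order at most $n/2+2$ are pointwise $O(\lambda T^{-1}\min(\phi,1))$.

The three terms of $S_\Gamma$ are then bounded by $h\Lambda\mathcal N_k$, $h\mathcal N_k$ and $\lambda\mathcal N_k$, respectively. For the first term of $H_\Gamma$, use $|\Gamma'R_u|\lesssim\phi/T$ and $h^2T/\lambda\le\phi$. For the other two, use (C), (20) and $M/\nu=-D+\mathcal O(1)p$.

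Next put $\mathcal D=\partial_t+(v+N/|N|)^i\partial_i$. Its spatial part has divergence $O(h+\lambda)=o(1/T)$. When we commute the eikonal equation with $\Gamma$, all terms with $k+1$ derivatives of $\zeta$ are contained in $\mathcal D\Gamma\zeta$. So (10) and (20) give

$$
\|\mathcal D\Gamma\zeta\|\le\|\Gamma W\|+Ch^\eta\mathcal N_k+Ch^2.\tag{27}
$$

It remains to treat the critical terms in (25). From now on, $C_0$ denotes absolute constants, which in particular are independent of $n$. Define

$$
\Xi=\mu^{-1}\Big(\partial_uW+Q^T\sum_j(\partial_uR_j)r_j\Big)=Q^T\partial_\theta V+\mathcal O(h^2)+\mathcal O(h)W .
$$

For small $\varepsilon$,

$$
|\Xi|+|\nabla_xU|\le\frac{C_0}{T\mu},\qquad|\mathcal L\Xi|\le\frac{C_0}{(T\mu)^2}.\tag{28}
$$

The first bound follows from Lemma 6 and (20). For the second, differentiate $PV=g(0,E^\circ)$ in Cartesian coordinates and use Lemma 7:

$$
(\partial_t+v\cdot\nabla+\mathcal A)\partial_{x_1}V=-\partial_{x_1}v\cdot\nabla V+O(h|\nabla V|+h^2).
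$$

Now $\partial_\theta=\iota\,\partial_{x_1}$. The contributions of the derivatives of $Q$ and $\iota$, and of the $\mathcal O$-terms in $\Xi$, are $O(h^{1-\eta}/(T\mu))$. This is $o((T\mu)^{-2})$.

**Lemma 8.** *Let $|\Gamma|=n$ and $\chi=\Gamma\zeta$. Let $S_\Gamma^\flat$ and $H_\Gamma^\flat$ be $S_\Gamma$ and $H_\Gamma$ with the critical terms removed. Then*

$$
\mathcal L(\Gamma W-\chi\Xi)=-\chi\,\mathcal L\Xi-(\mathcal D\chi)\,\Xi+S_\Gamma^\flat+\mu^{-1}\Pi H_\Gamma^\flat .
$$

*Proof.* By (12), equation (24) is a regrouping of

$$
\mathcal Q:=\mu(\partial_tW+B^i\partial_iW-S_0)+M(\mu\Xi)=0,
$$

where $S_0$ is a function of $(t,x,\sigma,W,E)$. Neither $S_0$ nor $\mu\Xi$ contains a derivative of $\zeta$.

Equation (25) is $\nu\mu^{-1}\Pi\Gamma(\mathcal Q/\nu)+\Gamma(\mu^{-1}\Pi^\perp\mathcal Q)=0$. Its critical terms are found by linearising in $(\zeta_u,p)$. Since $\mathcal Q=0$, they add up to $\mu^{-1}$ times the linearisation of $\mathcal Q$, namely

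$$
-\mu^{-1}\chi_uM\Xi+\partial_i\chi\,\big((v+N/|N|)^i-B^i\big)\Xi .
$$

This equals $-\mathcal L(\chi\Xi)+\chi\mathcal L\Xi+(\mathcal D\chi)\Xi$. ∎

### 5.5 Energy estimates

Let $\varpi(t,u)$ be the periodic function of mean one with

$$
\varpi_u=h^{-\eta}T\big(\phi^2-\langle\phi^2\rangle\big).
$$

By (19), the quantities $|\varpi-1|$, $|\varpi_t|$ and $h^{-\eta}T\langle\phi^2\rangle$ are all $o(1/T)$. This is where $T^2\lambda\ll1$ is needed.

Integration by parts in Cartesian coordinates gives

$$
\frac d{dt}\int\varpi|Y|^2dx=\int\Big[2\varpi Y\cdot\mathcal LY+Y\cdot\big(\varpi_t+\mu^{-1}\varpi_uM+\varpi\operatorname{div}v+O(h)\big)Y\Big]dx .
$$

The term containing $M$ is at most

$$
-\tfrac12h^{-\eta}T\|\phi\,\Pi Y\|^2+o(1/T)\|Y\|^2.
$$

Suppose $\mathcal LY=\mathsf S+\mu^{-1}\Pi\mathsf H$. Using the negative term to absorb $\Pi Y$, and using (28), we obtain

$$
\frac d{dt}\int\varpi|Y|^2dx\le\frac{C_0}T\|Y\|^2+C_0\|\sqrt\mu\,Y\|\,\|\sqrt\mu\,\mathsf S\|+\frac{C_0h^\eta}T\|\phi^{-1}\mathsf H\|^2.\tag{29}
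$$

Define

$$
\mathcal F_\Gamma=\begin{cases}\displaystyle\int\varpi|\Gamma W|^2dx+T^{-2}\|\Gamma\zeta\|^2,&|\Gamma|<n,\\[2mm]
\displaystyle\int\varpi|\Gamma W-\Xi\,\Gamma\zeta|^2dx+T^{-2}\mu_*^{-1}\|\Gamma\zeta\|^2,&|\Gamma|=n,\end{cases}
$$

and

$$
w_k=\mu_*^{(k-k_0)_+/2},\qquad\mathcal F=h^4+\sum_{|\Gamma|\le n}w_{|\Gamma|}\mathcal F_\Gamma .
$$

By (28), $\|\sqrt\mu\,\Gamma W\|^2\le C_0\mathcal F_\Gamma$ for every $\Gamma$. Together with (21), this gives

$$
\mathcal N_{k_0-1}^2\lesssim\mathcal F,\qquad w_k\mathcal N_k^2\lesssim\mu_*^{-1/2}\mathcal F\quad(k<n),\qquad\mathcal N_n^2\lesssim\mu_*^{-1}\!\sum_{|\Gamma|=n}\!\mathcal F_\Gamma+\mathcal N_{n-1}^2.\tag{30}
$$

For $|\Gamma|=k<n$, (25)–(27) and (29) give

$$
\dot{\mathcal F}_\Gamma\lesssim T^{-1}\mathcal N_k^2 .
$$

For $|\Gamma|=n$, (28) gives

$$
\|\sqrt\mu\,\chi\mathcal L\Xi\|\le\frac{C_0}{T\mu_*}\mathcal F_\Gamma^{1/2},\qquad\|\sqrt\mu\,(\mathcal D\chi)\Xi\|\le\frac{C_0}{T\sqrt{\mu_*}}\|\mathcal D\chi\| .
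$$

By (27), $\|\mathcal D\chi\|^2\le C_0\mu_*^{-1}\mathcal F_\Gamma+Ch^{2\eta}\mathcal N_n^2+Ch^4$. So Lemmas 6 and 8, with (26) and (29), give

$$
\dot{\mathcal F}_\Gamma\le\frac{C_0}{T\mu_*}\mathcal F_\Gamma+\frac CT\big(h^\eta\mathcal N_n^2+h^4\big).
$$

The weights $w_k$ are nonincreasing in time, and

$$
\dot w_n=-(1+o(1))\,\frac{n/2-10}{2T\mu_*}\,w_n .
$$

Now fix the even integer $n\ge100$ so that $(n/2-10)/2>C_0+2$. For small $\varepsilon$, the term $\dot w_n$ then absorbs all terms of the form $(T\mu_*)^{-1}w_n\mathcal F_\Gamma$. By (30),

$$
\dot{\mathcal F}\lesssim T^{-1}\mu_*^{-1/2}\mathcal F .
$$

By Lemma 6, $\int T^{-1}\mu_*^{-1/2}dt\lesssim1$. Hence, by Lemma 5,

$$
\mathcal N_{k_0-1}\lesssim\mathcal F^{1/2}\lesssim\mathcal F(t_1)^{1/2}\lesssim h^{5\eta}\beta .
$$

This improves the bound in (18).

### 5.6 Proof of (b)

While $\mu_*$ stays bounded away from zero, (20) and (28) bound $U$ in $C^1$ and $\vartheta$ in $C^2$. Both therefore continue smoothly, and (18) persists. By Lemma 6, $\mu_*$ tends to zero at a time

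$$
t^*=t_1+(1+o(1))T,\qquad\text{with}\quad T\mu_*=(1+o(1))(t^*-t).
$$

By (20),

$$
\partial_{x_1}L=\mu^{-1}\big(R_u+o(1/T)\big).
$$

We have $|R_u|\le(1+o(1))/T$ everywhere, and $R_u=-(1+o(1))/T$ at the minimum points of $\mu$. Hence

$$
\min_x\partial_{x_1}L=-\frac{1+o(1)}{t^*-t}.
$$

Thus $t_\varepsilon=t^*$, and $s(t_\varepsilon)=\bar s+O(m_1)\to s_*$.

The bound $|U|\lesssim a$ holds up to $t_0$ by Section 2, and up to $t_1$ by Proposition 4. Afterwards it holds because $|W|\lesssim\lambda/T\le a$. Finally, $U$ is uniformly Lipschitz in $z$ on $[t_1,t_\varepsilon)$, so (22) gives the $C^{1/3}$ bound. ∎
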